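\documentclass[fleqn,a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Maps with large faces: two-point function and distance statistics]{Planar maps with large faces:
two-point function and distance statistics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the law of the distance between two uniform points in the stable carpets and gaskets, which are the scaling
limits of planar maps with large faces, for every index $1<\alpha<2$. The two-point function is given by the second
logarithmic derivative of an explicit Fredholm determinant. To obtain it, we use a continued fraction to express
slice generating functions, for arbitrary bipartite face weights, through a Wiener--Hopf factor, which is also the linear part of a one-sided recursion.
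We deduce the exact tail of the distance at fixed volume, and a second formula in terms of the Bessel point process.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The simplest metric observable of a random planar map is the distance between two randomly chosen vertices. Its law is
encoded in the \emph{distance-dependent two-point function}. For large maps with small faces, this function was predicted by
Ambj\o rn and Watabiki \cite{AW} and derived from an exact enumeration by Bouttier, Di Francesco and Guitter \cite{GEOD}.
Their formula gives the law of the distance between two uniform points of the Brownian sphere.

Other geometries appear when the face degrees have a heavy tail, of index $\alpha\in(1,2)$. These \emph{maps with large
faces} were introduced by Le Gall and Miermont \cite{LGM}, and they arise as the gaskets of critical $O(n)$ loop models
\cite{BBG}. In such a map with $n$ vertices, the distance between two random points, divided by $n^{1/2\alpha}$, converges in
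law \cite{LGM,Marzouk}. Curien, Miermont and Riera \cite{CMR} proved that the whole map converges to a random metric space, the
$\alpha$-stable carpet or gasket.

The limiting distance is described in these works as an extremum of a label process built from a stable excursion and
infinitely many Brownian bridges. To our knowledge, its law has not been computed for any $\alpha<2$. The closest result is in
\cite{CMR}, where the two-point function is found when no weight is put on the volume. It is then a pure power, whose
coefficient amounts to the second moment of the distance. Explicit distance profiles are also available for block-weighted
quadrangulations \cite{DG,BGblock}, which are a different family of models. On the discrete side, Bouttier and Guitter
\cite{BG12} identified the two-point function, for any face weights, with the coefficients of a continued fraction. For bounded
degrees this gives the soliton formula of \cite{GEOD}, which involves determinants indexed by the finitely many roots of a
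characteristic polynomial. With large faces there is no such polynomial.

A related construction was used by Guitter for triangulations, quadrangulations and Eulerian triangulations
\cite{G15a,G15b,G16}, and related to Krikun's skeleton decomposition \cite{Krikun}. A pointed map is opened into a \emph{slice},
and the slice is cut along a \emph{dividing line} situated one step closer to the origin than its base. This produces a
one-sided recursion on the distance. In the three cases just cited, the solution is a bi-ratio of quantities $1-x^k$, where the
geometric sequence $x^k$ solves the recursion linearized at its fixed point.

We show that this form of the solution survives for bipartite maps with unbounded face degrees, and we compute the two-point
function of the stable carpets and gaskets for all $\alpha\in(1,2)$. The linearized recursion is now a renewal equation, and
$1-x^k$ is replaced by a Fredholm determinant built from a solution of this equation. The proof of this fact uses the continued
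fraction of \cite{BG12}. For large faces the renewal equation can be solved explicitly, and the determinant has a scaling limit.
Our main result is the formula \eqref{eq:main} for the two-point function. It gives the distribution function \eqref{eq:law} of
the distance at fixed volume and its exact tail \eqref{eq:tail}. A second expression \eqref{eq:bessel} relates the two-point
function to the hard edge of random matrix theory.

Section \ref{sec:maps} introduces slices (Section \ref{sec:slices}), recalls their continued fraction (Section
\ref{sec:fraction}) and defines the stable two-point function (Section \ref{sec:stable}). Section \ref{sec:recur} presents the
one-sided recursion (Section \ref{sec:line}) and computes its linear part (Section \ref{sec:linear}), with a path count
left to Appendix \ref{app:paths}. The solution is given in Section \ref{sec:solution}, first for general weights (Sections
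\ref{sec:density} and \ref{sec:biratio}) and then in explicit form for large faces (Section \ref{sec:bk}). Section
\ref{sec:stat} deals with distance statistics. We take the scaling limit (Sections \ref{sec:limit} and \ref{sec:twopoint}),
fix the volume (Section \ref{sec:fixed}) and derive the second expression (Section \ref{sec:short} and Appendix \ref{app:edge}).
Section \ref{sec:conclusion} lists some remaining questions.

\section{Maps with large faces, two-point function and slices}
\label{sec:maps}

\subsection{Bipartite maps and slices: basic facts}
\label{sec:slices}
The material of this Section is taken from \cite{GEOD,BDG,BG12}. Consider bipartite planar maps with a marked vertex, the
\emph{origin}, and a marked edge. Each face of degree $2p$ has a weight $q_p\geq 0$, and each vertex other than the origin has a
weight $t>0$. The marked edge joins two vertices at distances $d-1$ and $d$ from the origin, for some $d\geq 1$. Opening the map
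along the leftmost geodesic from this edge to the origin gives a \emph{slice} of \emph{depth} $d$. The marked edge becomes its
\emph{base} and the origin its \emph{apex}. A single edge with no inner face is also counted as a slice, of depth $1$ and weight
$t$. We write $R_k$ for the generating function of slices of depth at most $k$, so that $R_k=0$ for $k\leq 0$, and we set
$R=\lim_{k\to\infty}R_k$.

To \emph{place a slice at level $k$} is to label its vertices by their distance to the apex, shifted so that the base has labels
$k$ and $k-1$. If the slice is not a single edge, its base is incident to an inner face, of degree $2p$ say. The labels along the
other edges of this face form a path from $k$ to $k-1$ with $2p-1$ steps $\pm1$. Cutting along the leftmost geodesics issued from
this face leaves one sub-slice for each down step $j\to j-1$, placed at level $j$. This decomposition is bijective, whence
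\begin{equation}
R_k=t+\sum_{p\geq 1}q_p\sum_{\substack{\text{paths }k\to k-1\\ \text{with }2p-1\text{ steps}}}\ \prod_{\text{down steps }j\to j-1}R_j\ ,
\qquad k\geq 1 .
\label{eq:classical}
\end{equation}
By iteration, a slice is encoded by a finite plane tree whose nodes are its successive sub-slices. A slice placed at level $k$ has
depth at most $k$ if and only if all these nodes have a positive level. Without this constraint we get
\begin{equation}
R=t+G(R)\ ,\qquad G(s)=\sum_{p\geq 1}q_p\binom{2p-1}{p}s^p .
\label{eq:R}
\end{equation}
Unless otherwise stated, we assume that $R$ remains finite when $t$ is replaced by some larger value $t'$. Then $G$ converges
beyond $R=R(t)$ and, by convexity,
\begin{equation*}
G'(R)\leq \frac{G(R(t'))-G(R(t))}{R(t')-R(t)}=1-\frac{t'-t}{R(t')-R(t)}<1 .
\end{equation*}

\subsection{A classical continued fraction}
\label{sec:fraction}
Let $W_\ell$ be the generating function of rooted bipartite maps whose root face has degree $2\ell$, where the root face and the
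root vertex carry no weight. We use the identities \cite{BG12,BDG}
\begin{equation}
\sum_{\ell\geq 0}W_\ell X^\ell=\cfrac{1}{1-\cfrac{R_1X}{1-\cfrac{R_2X}{1-\cdots}}}\ ,
\qquad \frac{\partial}{\partial t}(tW_\ell)=\binom{2\ell}{\ell}R^\ell .
\label{eq:fraction}
\end{equation}
Integrate the second one, using $dt=(1-G'(R))\,dR$. Since $\binom{2\ell}{\ell}s^\ell$ is the moment of order $2\ell$ of the
arcsine law on $[-2\sqrt s,2\sqrt s]$, we find that $W_\ell$ is the moment of order $2\ell$ of the even probability density
\begin{equation}
\rho(x)=\frac{1}{\pi t}\int_{x^2/4}^{R}\frac{1-G'(s)}{\sqrt{4s-x^2}}\,ds\ ,\qquad |x|<2\sqrt R .
\label{eq:rho}
\end{equation}
By the standard correspondence between continued fractions and orthogonal polynomials, the first identity then reads
\begin{equation}
R_k=\frac{\|P_k\|^2}{\|P_{k-1}\|^2}\ ,\qquad k\geq 1,
\label{eq:norms}
\end{equation}
where $P_k$ is the monic orthogonal polynomial of degree $k$ in $L^2(\rho)$. These formulas only require $R$ to be finite, so they
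also hold at a critical value of $t$.

\subsection{Large faces and the stable two-point function}
\label{sec:stable}
Fix $\alpha\in(1,2)$. We work with the face weights of Ambj\o rn, Budd and Makeenko \cite{ABM}, defined by
\begin{equation}
G(s)=\frac{(1-s)^\alpha-1+\alpha s}{\alpha}\ ,\qquad\text{so that}\quad 1-G'(s)=(1-s)^{\alpha-1}.
\label{eq:weights}
\end{equation}
They are non-negative, and $q_p$ is asymptotically proportional to $4^{-p}p^{-\alpha-1/2}$. The critical vertex weight is
$1/\alpha$. With the parametrization
\begin{equation*}
t=\frac{z}{\alpha}\ ,\qquad z=1-\ve^{2\alpha}\ ,\qquad 0<\ve<1 ,
\end{equation*}
equation \eqref{eq:R} gives $R=1-(1-z)^{1/\alpha}=1-\ve^2$. Thus
\begin{equation*}
R=\sum_{n\geq 1}\omega_nz^n\ ,\qquad \omega_n\underset{n\to\infty}{\sim}\omega(n)\ ,\qquad
\omega(v)\equiv\frac{v^{-1-1/\alpha}}{\alpha\,\Gamma(1-1/\alpha)} .
\end{equation*}
Among the slices which contribute to $z^n$, pick one with a probability proportional to its weight, and call $d_n$ its depth. Then
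\begin{equation}
R-R_k=\sum_{n\geq 1}\omega_nz^n\,\PP(d_n>k) .
\label{eq:series}
\end{equation}
The only probabilistic input that we need is the convergence in law
\begin{equation}
n^{-1/2\alpha}\,d_n\ \underset{n\to\infty}{\longrightarrow}\ D ,
\label{eq:D}
\end{equation}
proved in \cite{LGM} (see also \cite{Marzouk}). Here and below, $1/2\alpha$ stands for $1/(2\alpha)$. By the same references, all
critical weight sequences with large faces of index $\alpha$ lead to the same limit up to a constant factor. The choice
\eqref{eq:weights} therefore only fixes the unit of length. In the language of \cite{CMR}, $D$ is the distance between two
independent uniform points of the $\alpha$-stable carpet or gasket of volume $1$.

At volume $v$, this distance becomes $v^{1/2\alpha}D$. We define the \emph{two-point function}, in its cumulative form, as
\begin{equation}
U(r)=\int_0^\infty \omega(v)\,e^{-v}\,\PP\big(v^{1/2\alpha}D>r\big)\,dv\ ,\qquad r>0 .
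\label{eq:U}
\end{equation}
For $\alpha=2$ the weights \eqref{eq:weights} describe quadrangulations, and the result of \cite{AW,GEOD} is
$U(r)=3/\sinh^2(\sqrt{3/2}\,r)$.

\section{A one-sided recursion relation for slice generating functions}
\label{sec:recur}
The relation \eqref{eq:classical} couples $R_k$ to levels on both sides of $k$. In this Section we trade it for a relation
\begin{equation}
R_k=\mathcal K(R_{k-1},R_{k-2},\ldots)\ ,\qquad k\geq 1,
\label{eq:onesided}
\end{equation}
with a kernel $\mathcal K$ independent of $k$, and we determine the linear part of $\mathcal K$ at its fixed point. The face weights
are arbitrary until Section \ref{sec:bk}.

\subsection{The dividing line and the kernel}
\label{sec:line}
Place a slice at level $k$ and iterate the decomposition of Section \ref{sec:slices}, but leave intact every sub-slice whose level
is smaller than $k$. The bases of the intact sub-slices, taken in planar order, form what we call the dividing line. For
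quadrangulations they all have level $k-1$, as in \cite{G15b}. A larger face may cross several levels at once, so that any level
$k-j$ with $j\geq1$ can occur.

Let $\mathcal K(X_1,X_2,\ldots)$ be the generating function of the part which has been decomposed, with a weight $X_j$ for each
intact sub-slice at level $k-j$. This part only involves levels relative to $k$, so $\mathcal K$ does not depend on $k$. All its
nodes have a level at least $k\geq1$. The slice therefore has depth at most $k$ if and only if each intact sub-slice at level
$k-j$ has depth at most $k-j$. This proves \eqref{eq:onesided}. Dropping the constraint gives $R=\mathcal K(R,R,\ldots)$.

\subsection{The linear part of the kernel}
\label{sec:linear}
We set
\begin{equation*}
a_j=\frac{\partial\mathcal K}{\partial X_j}(R,R,\ldots)\ ,\qquad A(y)=\sum_{j\geq1}a_jy^j .
\end{equation*}
Thus $a_j$ counts slices of arbitrary depth from which one sub-slice of the dividing line, at relative level $-j$, has been
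removed. Follow the branch of the tree which leads to this sub-slice. A step of the branch which changes the level by $h$ has the
weight
\begin{equation*}
\gamma(h)=\sum_{p\geq1}q_pR^{p-1}n_p(h) ,
\end{equation*}
where $n_p(h)$ is the number of paths from $0$ to $-1$ with $2p-1$ steps and with a marked down step $h\to h-1$. Indeed the $p-1$
other sub-slices are unconstrained. Hence $a_j$ is the total weight of the walks with step weights $\gamma$ which start at $0$, stay
non-negative until their last step, and end at $-j$.

We check in Appendix \ref{app:paths} that $\gamma$ is even and that
\begin{equation}
\chi(y)\equiv 1-\sum_{h\in\mathbb Z}\gamma(h)y^h=\int_0^1\Big(1-G'\big(R\,(c+(1-c)v^2)\big)\Big)dv\ ,\qquad
c=\frac{2+y+y^{-1}}{4},
\label{eq:chi}
\end{equation}
for $y$ in a neighborhood of the unit circle. In particular $\gamma$ has exponential tails and total mass $G'(R)<1$. It is the
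step distribution of a symmetric random walk with killing, and $(a_j)$ is the distribution of its first strict ladder height. The
Wiener--Hopf factorization \cite[Section XVIII.3]{Feller} gives
\begin{equation}
\chi(y)=C\,(1-A(y))\,(1-A(1/y))\ ,\qquad |y|=1,
\label{eq:WH}
\end{equation}
with a constant $C>0$. Moreover $A(1)\leq G'(R)<1$ and $a_j\leq(1-G'(R))^{-1}\sum_{h\geq j}\gamma(h)$. It follows that $1-A$ is
holomorphic and has no zero in a neighborhood of the closed unit disk.

\section{Solution of the recursion}
\label{sec:solution}
Define numbers $b_k$ by the Laurent expansion, on the unit circle,
\begin{equation}
\frac{1-A(1/y)}{1-A(y)}=\sum_{k\in\mathbb Z}b_ky^k .
\label{eq:bdef}
\end{equation}
They decay exponentially. Multiplying by $1-A(y)$ shows that they solve the linearization of \eqref{eq:onesided}, namely
$b_k=\sum_{j\geq1}a_jb_{k-j}$ for $k\geq1$. We shall prove that the solution of the nonlinear recursion is
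\begin{equation}
R_k=R\,\frac{u_k\,u_{k+3}}{u_{k+1}\,u_{k+2}}\ ,\qquad u_k=\det\big(\delta_{i,j}-b_{k+i+j}\big)_{i,j\geq0}>0\ ,\qquad k\geq1 .
\label{eq:biratio}
\end{equation}
For quadrangulations we have $A(y)=xy$ for some $x$, hence $b_k=(1-x^2)x^k$ and $u_k=1-x^k$, which is the formula of
\cite{GEOD,G15b}. The passage from \eqref{eq:norms} to a Fredholm determinant is an identity of the
Geronimo--Case--Borodin--Okounkov type \cite{GC,BO,BE}. We include a direct proof of the version that we need.

\subsection{The density $\boldsymbol{\rho}$ in terms of the kernel}
\label{sec:density}
In \eqref{eq:rho}, set $x=2\sqrt R\cos\theta$ with $0<\theta<\pi$, and $s=R\,(c+(1-c)v^2)$ with $c=\cos^2\theta$. Comparing with
\eqref{eq:chi} and \eqref{eq:WH}, we obtain
\begin{equation*}
\rho(x)=\frac{\sqrt R}{\pi t}\,\sin\theta\ \chi(e^{2\ii\theta})=\frac{C\sqrt R}{\pi t}\,\sin\theta\ |Q(\theta)|^2\ ,\qquad
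Q(\theta)\equiv1-A(e^{2\ii\theta}) .
\end{equation*}
Up to a constant factor, multiplication by $\sin\theta$ is therefore an isometry from $L^2(\rho)$ onto the space $\mathcal H$ of
real square-integrable functions on $(0,\pi)$ with the scalar product
\begin{equation*}
\langle f,g\rangle=\frac1\pi\int_0^\pi f\,g\,|Q|^2\,d\theta .
\end{equation*}
Let $e_n=\sqrt2\sin n\theta$, let $\mathcal H_n$ be the span of $e_1,\ldots,e_n$, and let $h_n$ be the squared distance from $e_n$
to $\mathcal H_{n-1}$ in $\mathcal H$. Since $R^{(n-1)/2}\sin n\theta/\sin\theta$ is a monic polynomial of degree $n-1$ in $x$,
equation \eqref{eq:norms} becomes
\begin{equation}
R_k=R\,\frac{h_{k+1}}{h_k} .
\label{eq:h}
\end{equation}

\subsection{The bi-ratio formula}
\label{sec:biratio}
For $n\geq1$, introduce
\begin{equation*}
f_n=\frac{\sqrt2\,\im(e^{\ii n\theta}Q)}{|Q|^2}=\frac1{|Q|^2}\Big(e_n-\sum_{j\geq1}a_je_{n+2j}\Big).
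\end{equation*}
Since $\sum a_j<1$, the linear map $e_n\mapsto e_n-\sum_ja_je_{n+2j}$ is bounded and invertible on the closed span of
$(e_m)_{m\geq n}$, for every $n$. Also, $|Q|$ is bounded above and below. Hence $(f_m)_{m\geq n}$ is a Riesz basis of the space of
functions $f$ such that $|Q|^2f$ has no component along $e_1,\ldots,e_{n-1}$ in its sine expansion. This space is
$\mathcal H_{n-1}^\perp$. Moreover $\langle f_n,e_n\rangle=1$.

The projections of $e_n$ and $f_n$ on the line $\mathcal H_n\cap\mathcal H_{n-1}^\perp$ thus have scalar product $1$. The first one
has squared norm $h_n$, so the second one has squared norm $1/h_n$. In other words, $1/h_n$ is the squared distance from $f_n$ to
the closed span of $(f_m)_{m>n}$.

From $2\im(w)\im(w')=\re(w\overline{w'})-\re(ww')$ and \eqref{eq:bdef}, we get
\begin{equation*}
\langle f_m,f_n\rangle=\delta_{m,n}-\frac1\pi\int_0^\pi\re\Big(e^{\ii(m+n)\theta}\,Q/\overline Q\Big)d\theta
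=\delta_{m,n}-b_{(m+n)/2} ,
\end{equation*}
where the last term is absent if $m+n$ is odd. The Gram matrix of $(f_m)_{m\geq n}$ is positive and invertible, and it differs from
the identity by a trace class operator. It splits according to parity into two blocks, with determinants $u_n>0$ and $u_{n+1}>0$.
The squared distance above is the ratio of two consecutive Gram determinants, so that
\begin{equation*}
\frac1{h_n}=\frac{u_nu_{n+1}}{u_{n+1}u_{n+2}}=\frac{u_n}{u_{n+2}} .
\end{equation*}
Together with \eqref{eq:h}, this proves \eqref{eq:biratio}.

\subsection{Computation of $\boldsymbol{b_k}$ for large faces}
\label{sec:bk}
From now on the weights are those of \eqref{eq:weights}. Define $\varphi_0>0$ by $\tanh\varphi_0=\ve$, so that
$\sinh^2\varphi_0=\ve^2/R$. Equation \eqref{eq:chi} becomes $\chi(y)=\ve^{2\alpha-2}\,\psi(s(y))$, where
\begin{equation}
\psi(s)=\int_0^1\big(1+s(1-v^2)\big)^{\alpha-1}dv={}_2F_1\big(1-\alpha,1;\tfrac32;-s\big)\ ,\qquad
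s(y)=\frac{2-y-y^{-1}}{4\sinh^2\varphi_0} .
\label{eq:psi}
\end{equation}
The function $\psi$ does not depend on $\ve$. It is holomorphic outside $(-\infty,-1]$ and positive on $(-1,\infty)$, and $|\psi(s)|$
grows like $|s|^{\alpha-1}$. In the upper half-plane its argument lies in $(0,(\alpha-1)\pi)$. It extends continuously to the real
axis from above, with
\begin{equation}
\psi(-1)=\frac1{2\alpha-1}\ ,\qquad
\im\psi(-w+\ii0)=\frac{\sin(\pi(\alpha-1))}2\,\mathrm B(\alpha,\tfrac12)\,\frac{(w-1)^{\alpha-1/2}}{\sqrt w}
\label{eq:cut}
\end{equation}
for $w\geq1$, where $\mathrm B$ is the beta function. This extension has no zero. The two functions
\begin{equation}
\eta(w)=\frac1\pi\arg\psi(-w+\ii0)\ ,\qquad m(w)=\frac1\pi\,\frac{\im\psi(-w+\ii0)}{|\psi(-w+\ii0)|^2}
\label{eq:etam}
\end{equation}
are therefore continuous, non-negative and bounded on $[1,\infty)$, and $\eta\leq\alpha-1$.

We factorize $\psi$ as is done for subordinate Brownian motions \cite{Kwasnicki}. Since $\log\psi$ has a bounded imaginary part and
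vanishes at $0$, the Poisson formula gives
\begin{equation*}
\log\psi(s)=\int_1^\infty\eta(w)\Big(\frac1w-\frac1{w+s}\Big)dw=-\int_1^\infty\eta(w)\,\frac{\partial}{\partial w}\log\Big(1+\frac sw\Big)dw .
\end{equation*}
Parametrize $w$ by $w(\varphi)=\sinh^2\varphi/\sinh^2\varphi_0$ with $\varphi\geq\varphi_0$. Then $s(e^{-2\varphi})=-w(\varphi)$ and
\begin{equation*}
1+\frac{s(y)}{w(\varphi)}=\frac{(1-e^{-2\varphi}y)\,(1-e^{-2\varphi}/y)}{(1-e^{-2\varphi})^2} .
\end{equation*}
On the unit circle we thus have $\psi(s(y))=\Pi_\ve(y)\,\Pi_\ve(1/y)$, with
\begin{equation*}
\Pi_\ve(y)=\exp\Big(-\int_{\varphi_0}^\infty\eta(w(\varphi))\,\frac\partial{\partial\varphi}\log\frac{1-e^{-2\varphi}y}{1-e^{-2\varphi}}\,d\varphi\Big).
\end{equation*}
This function is holomorphic and has no zero for $|y|<e^{2\varphi_0}$. By \eqref{eq:WH}, the ratio $\Pi_\ve(y)/(1-A(y))$ is
proportional on the unit circle to $(1-A(1/y))/\Pi_\ve(1/y)$. It extends to a bounded entire function, so it is constant. This
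determines the linear part of the kernel: $1-A(y)=\Pi_\ve(y)/\Pi_\ve(0)$.

Changing $y$ into $1/y$ in \eqref{eq:bdef}, we may now write
\begin{equation*}
b_k=\frac1{2\ii\pi}\oint_{|y|=1}y^{k-1}\,\frac{\Pi_\ve(y)^2}{\psi(s(y))}\,dy .
\end{equation*}
For $k\geq1$, the integrand is bounded and holomorphic in the unit disk minus the segment $[0,e^{-2\varphi_0}]$. The upper side of
this segment is sent by $s$ to the upper side of the cut of $\psi$. Shrinking the contour onto the segment yields
\begin{equation}
b_k=2\int_{\varphi_0}^\infty e^{-2k\varphi}\,\Pi_\ve(e^{-2\varphi})^2\,m(w(\varphi))\,d\varphi\ ,\qquad k\geq 1,
\label{eq:bk}
\end{equation}
where
\begin{equation}
\log\Pi_\ve(e^{-2\varphi})=\int_{\varphi_0}^\infty\eta(w(\varphi'))\,\big(\coth\varphi'-\coth(\varphi+\varphi')\big)\,d\varphi' .
\label{eq:Pieps}
\end{equation}
The single geometric sequence found for quadrangulations is replaced by a positive mixture of such sequences.

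\section{Distance statistics}
\label{sec:stat}
With $\eta$ and $m$ as in \eqref{eq:etam}, define for $\kappa\geq1$
\begin{equation}
\Pi(\kappa)=\exp\Big(\int_1^\infty\frac{\kappa\,\eta(\xi^2)}{\xi\,(\kappa+\xi)}\,d\xi\Big)\ ,\qquad
M(\kappa)=\frac{\Pi(\kappa)^2\,m(\kappa^2)}{2\kappa} .
\label{eq:M}
\end{equation}
Our main result is that, for every $\alpha\in(1,2)$ and $r>0$, the two-point function \eqref{eq:U} is
\begin{equation}
\begin{split}
U(r)&=-2\,\frac{d^2}{dr^2}\log\tau(r)\ ,\\
\tau(r)&=\sum_{n\geq0}\frac{(-1)^n}{n!}\int_{[1,\infty)^n}\ \prod_{i<j}\Big(\frac{\kappa_i-\kappa_j}{\kappa_i+\kappa_j}\Big)^2\
\prod_{i=1}^nM(\kappa_i)\,e^{-2\kappa_ir}\,d\kappa_i\ >0 .
\end{split}
\label{eq:main}
\end{equation}
Note that $\Pi(\kappa)\leq(1+\kappa)^{\alpha-1}$, so the series converges and defines a holomorphic function for $\re r>0$. We prove
\eqref{eq:main} in Sections \ref{sec:limit} and \ref{sec:twopoint}. The \emph{scaling limit} will mean $\ve\to0$ with
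$\ve k\to r>0$.

\subsection{Scaling limit of the slice generating functions}
\label{sec:limit}
By \eqref{eq:bk}, $b_{k+i+j}=\int x^{i}x^{j}\,\mu_k(dx)$ for a positive measure $\mu_k$ on $[0,e^{-2\varphi_0}]$. The identity
$\det(1-TT^*)=\det(1-T^*T)$ shows that $u_k$ is the Fredholm determinant associated with the kernel $1/(1-xx')$ on $L^2(\mu_k)$.
Setting $\varphi=\varphi_0\kappa$, we get
\begin{equation*}
\begin{split}
u_k=\sum_{n\geq0}\frac{(-1)^n}{n!}\int_{[1,\infty)^n}&\det\Big(\frac{2\varphi_0}{1-e^{-2\varphi_0(\kappa_i+\kappa_j)}}\Big)_{1\leq i,j\leq n}\\
&\times\prod_{i=1}^ne^{-2k\varphi_0\kappa_i}\,\Pi_\ve(e^{-2\varphi_0\kappa_i})^2\,m(w(\varphi_0\kappa_i))\,d\kappa_i .
\end{split}
\end{equation*}
In the scaling limit, $k\varphi_0\to r$ and $w(\varphi_0\kappa)\to\kappa^2$. Since $\sinh x\geq x$, we have
\begin{equation*}
0\leq\varphi_0\big(\coth(\varphi_0\xi)-\coth(\varphi_0(\kappa+\xi))\big)\leq\frac1\xi-\frac1{\kappa+\xi} ,
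\end{equation*}
and the upper bound is also the limit. By \eqref{eq:Pieps}, $\Pi_\ve(e^{-2\varphi_0\kappa})$ is at most $(1+\kappa)^{\alpha-1}$ and tends
to $\Pi(\kappa)$. The $n\times n$ matrix is positive semi-definite with diagonal entries at most $1/2+2\varphi_0$, so its determinant
lies in $[0,1]$ for small $\ve$. It tends to the Cauchy determinant
\begin{equation*}
\det\Big(\frac1{\kappa_i+\kappa_j}\Big)=\prod_i\frac1{2\kappa_i}\ \prod_{i<j}\Big(\frac{\kappa_i-\kappa_j}{\kappa_i+\kappa_j}\Big)^2 .
\end{equation*}
Dominated convergence gives $u_k\to\tau(r)$.

To take discrete derivatives in this limit, we need a bound on $R-R_k$. Denote by $R_k^\star$ the value of $R_k$ at the critical
point $z=1$. There, the density \eqref{eq:rho} is proportional to $(1-x^2/4)^{\alpha-1/2}$. Its orthogonal polynomials are the
Gegenbauer polynomials, and \eqref{eq:norms} gives
\begin{equation}
R_k^\star=\frac{k\,(k+2\alpha-1)}{(k+\alpha)(k+\alpha-1)}=1-\frac{\alpha(\alpha-1)}{(k+\alpha)(k+\alpha-1)} .
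\label{eq:critical}
\end{equation}
By \eqref{eq:series}, $R-R_k\leq1-R_k^\star$. Since $R_k\geq t$, the sequence $\Delta_k=-\log(R_k/R)$ is $O(k^{-2})$ uniformly for
small $\ve$. It is also non-negative and non-increasing. With $L_k=\log(u_ku_{k+1})$, formula \eqref{eq:biratio} reads
\begin{equation*}
L_{k+2}-2L_{k+1}+L_k=-\Delta_k .
\end{equation*}
As $\tau$ tends to $1$ at infinity, there is an $r_0>r$ such that $L_k$ stays bounded for $r_0\leq\ve k\leq2r_0$. Its second
differences are $O(\ve^2)$ for $\ve k\geq r/2$, so it also stays bounded for $r/2\leq\ve k\leq r_0$. This proves that $\tau(r)>0$, and
that $L_k\to2\log\tau(r)$.

Finally, the monotonicity of $\Delta_k$ gives, for $1\leq l<k/2$,
\begin{equation*}
-\frac{L_{k+2l}-2L_{k+l}+L_k}{l^2}\leq\Delta_k\leq-\frac{L_k-2L_{k-l}+L_{k-2l}}{l^2} .
\end{equation*}
Divide by $\ve^2$, take the scaling limit with $\ve l\to h$, and then let $h\to0$. Both bounds tend to $-2(\log\tau)''(r)$. Since
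$R\to1$, we conclude that, in the scaling limit,
\begin{equation}
\frac{R-R_k}{\ve^2}\ \longrightarrow\ \widetilde U(r)\equiv-2\,(\log\tau)''(r) .
\label{eq:scaling}
\end{equation}

\subsection{The two-point function}
\label{sec:twopoint}
We first determine the behavior of $\widetilde U$ at infinity. For $\re r\geq1$, the term $n=1$ of the series $\tau$ is
$O(e^{-2\re r})$ and the sum of the terms $n\geq2$ is $O(e^{-4\re r})$. The same bounds hold for their derivatives, by Cauchy's
formula. For large $\re r$ we thus have
\begin{equation*}
\widetilde U(r)=8\int_1^\infty\kappa^2M(\kappa)\,e^{-2\kappa r}\,d\kappa+O(e^{-4\re r}) .
\end{equation*}
From \eqref{eq:cut}, as $\kappa\to1$,
\begin{equation*}
M(\kappa)\sim\frac{(2\alpha-1)^2\,\Pi(1)^2\sin(\pi(\alpha-1))\,\mathrm B(\alpha,\frac12)}{4\pi}\,\big(2(\kappa-1)\big)^{\alpha-1/2} .
\end{equation*}
Watson's lemma and the reflection formula then give
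\begin{equation}
\widetilde U(r)\sim\frac{\sqrt\pi\,(\alpha-1)(2\alpha-1)^2\,\Pi(1)^2}{\Gamma(2-\alpha)}\ r^{-\alpha-1/2}\,e^{-2r}
\label{eq:larger}
\end{equation}
as $|r|\to\infty$, uniformly in the sector $|\arg r|\leq\pi/4$.

We can now identify $\widetilde U$ with $U$. Fix $\delta>0$ and split the sum \eqref{eq:series} at $n=\delta\ve^{-2\alpha}$. By
\eqref{eq:D}, $\PP(d_n>k)$ tends to $\PP(v^{1/2\alpha}D>r)$ when $\ve^{2\alpha}n\to v$, for all but countably many $v$. By dominated
convergence,
\begin{equation*}
\ve^{-2}\sum_{n>\delta\ve^{-2\alpha}}\omega_nz^n\,\PP(d_n>k)\ \longrightarrow\ \int_\delta^\infty\omega(v)\,e^{-v}\,\PP\big(v^{1/2\alpha}D>r\big)\,dv .
\end{equation*}
For the remaining terms, set $\ve'=\delta^{-1/2\alpha}\ve$ and $z'=1-\ve'^{\,2\alpha}$. If $n\leq\delta\ve^{-2\alpha}$ and $\ve$ is small,
then $z^n\leq1\leq4z'^{\,n}$. These terms therefore sum to at most $4$ times the value of $R-R_k$ at $z'$. By \eqref{eq:scaling}, their
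contribution to the limit is at most
\begin{equation*}
4\,\delta^{-1/\alpha}\,\widetilde U\big(\delta^{-1/2\alpha}r\big),
\end{equation*}
which tends to $0$ with $\delta$ by \eqref{eq:larger}. Hence $U=\widetilde U$, and \eqref{eq:main} is proved.

\subsection{Statistics of distances at fixed volume}
\label{sec:fixed}
A change of variable in \eqref{eq:U} gives, for $\lambda>0$,
\begin{equation}
\int_0^\infty e^{-\lambda v}\,\omega(v)\,\PP\big(v^{1/2\alpha}D>r\big)\,dv=\lambda^{1/\alpha}\,U\big(r\lambda^{1/2\alpha}\big) .
\label{eq:laplace}
\end{equation}
The left-hand side is holomorphic for $\re\lambda>0$. The meromorphic function $U=-2(\log\tau)''$ therefore has no pole in the sector
$|\arg r|<\pi/(4\alpha)$, and \eqref{eq:laplace} holds in the whole half-plane.

\subsubsection*{$\triangleright$ The distribution function}
By \eqref{eq:larger}, the right-hand side of \eqref{eq:laplace} is integrable along vertical lines. Laplace inversion shows that
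$v\mapsto\PP(v^{1/2\alpha}D>r)$ coincides almost everywhere with a continuous function. Being monotone, it coincides with it
everywhere. At $v=1$ we obtain the law of the distance between two uniform points of the stable carpet or gasket:
\begin{equation}
\PP(D>r)=-\frac{\alpha\,\Gamma(1-1/\alpha)}{\ii\pi}\int_{\Lambda-\ii\infty}^{\Lambda+\ii\infty}e^\lambda\,\lambda^{1/\alpha}\,
(\log\tau)''\big(r\lambda^{1/2\alpha}\big)\,d\lambda
\label{eq:law}
\end{equation}
for all $r>0$, with an arbitrary $\Lambda>0$.

\subsubsection*{$\triangleright$ Large distances}
Choose $\Lambda=(r/\alpha)^{2\alpha/(2\alpha-1)}$ and write $\lambda=\Lambda(1+\ii s)$. Then
$r\lambda^{1/2\alpha}=\alpha\Lambda(1+\ii s)^{1/2\alpha}$, so \eqref{eq:larger} applies uniformly along the contour as $r\to\infty$. The
exponential factor of the integrand is
\begin{equation*}
e^{\lambda-2r\lambda^{1/2\alpha}}=e^{-(2\alpha-1)\Lambda}\,e^{\Lambda g(s)}\ ,\qquad g(s)=\ii s-2\alpha\big((1+\ii s)^{1/2\alpha}-1\big).
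\end{equation*}
We have $g(s)=-\frac{2\alpha-1}{4\alpha}s^2+O(s^3)$ near $0$. The real part of $g$ is strictly decreasing in $|s|$ and is of order
$-|s|^{1/2\alpha}$ at infinity, while the other factors grow at most polynomially in $s$. Laplace's method applies, and gives
\begin{equation}
\PP(D>r)\underset{r\to\infty}{\sim}c_\alpha\,\Lambda^{\frac1\alpha-\alpha}\,e^{-(2\alpha-1)\Lambda}\ ,\qquad
\Lambda=\Big(\frac r\alpha\Big)^{\frac{2\alpha}{2\alpha-1}} ,
\label{eq:tail}
\end{equation}
with
\begin{equation*}
c_\alpha=\alpha^{1-\alpha}\,(\alpha-1)\,(2\alpha-1)^{3/2}\ \frac{\Gamma(1-1/\alpha)}{\Gamma(2-\alpha)}\ \Pi(1)^2 .
\end{equation*}
The decay rate in \eqref{eq:larger} equals $2$ for every $\alpha<2$, whereas it equals $\sqrt6$ for $\alpha=2$. In the first case it
is set by the branch point of $\psi$ at $-1$. In the second case $\psi(s)=1+2s/3$ has no branch point, and the rate is set by its
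zero at $-3/2$.

\subsection{Short distances and the Bessel point process}
\label{sec:short}
The series $\tau$ is an expansion at large $r$. We end with a formula which is better suited to small $r$. Set $\nu=\alpha-1/2$. Let
$(x_i)$ be the Bessel point process of parameter $\nu$, that is, the determinantal process on $(0,\infty)$ with kernel
\begin{equation*}
K(x,x')=\frac14\int_0^1J_\nu(\sqrt{xs})\,J_\nu(\sqrt{x's})\,ds .
\end{equation*}
Let $B,B_1,B_2,\ldots$ be independent variables with the Beta$(\alpha,1/2)$ law, independent of $(x_i)$, and put
$\sigma(x)=\PP(Bx\leq1)$. We claim that
\begin{equation}
U(r)=\frac{\alpha(\alpha-1)}{r^2}-1-2\,\frac{d^2}{dr^2}\log F(r)\ ,\qquad F(r)=\PP\big(B_ix_i>r^2\text{ for all }i\big) .
\label{eq:bessel}
\end{equation}
Equivalently, $F(r)=\EE\prod_i(1-\sigma(x_i/r^2))=\det(1-T_r)$, where $T_r$ is the operator with kernel
$\sigma(x/r^2)^{1/2}K(x,x')\,\sigma(x'/r^2)^{1/2}$. We shall use that $\sigma(x)\leq x^{-\alpha}$, and that $x^\alpha\sigma(x)$ tends to
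$1/(\alpha\mathrm B(\alpha,\frac12))$ at infinity.

In \eqref{eq:rho}, write $\zeta=1-x^2/4$ and $s=1-\zeta v$. If $\rho^\star$ denotes the density at $z=1$, we find
\begin{equation}
z\,\rho(x)=\rho^\star(x)\,\big(1-\sigma(\zeta/\ve^2)\big) .
\label{eq:thin}
\end{equation}
Let $\Phi_k$ be the $k\times k$ Hankel determinant of the moments of $z\rho$, divided by that of $\rho^\star$. Then $\Phi_0=1$,
$\Phi_1=z$, and $R_k/R_k^\star=\Phi_{k+1}\Phi_{k-1}/\Phi_k^2$ by \eqref{eq:norms}. Summing twice,
\begin{equation}
\log\Phi_k=k\log z+\sum_{j=1}^{k-1}(k-j)\log\frac{R_j}{R_j^\star} .
\label{eq:sumtwice}
\end{equation}
Now $R_j^\star-R_j=\sum_n\omega_n(1-z^n)\,\PP(d_n\leq j)$ lies between $0$ and $\ve^2$, and $R_j^\star\geq2/3$. When $\ve j\to r$, the
quantity $\ve^{-2}(R_j^\star-R_j)$ tends to
\begin{equation}
V(r)\equiv\int_0^\infty\omega(v)\,(1-e^{-v})\,\PP\big(v^{1/2\alpha}D\leq r\big)\,dv=1+U(r)-\frac{\alpha(\alpha-1)}{r^2} .
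\label{eq:V}
\end{equation}
The first expression follows from \eqref{eq:D} by dominated convergence, and the second from \eqref{eq:critical} and
\eqref{eq:scaling}. We show in Appendix \ref{app:edge} that $\Phi_k\to F(r)^2$ in the scaling limit. Since $k\log z\to0$, equation
\eqref{eq:sumtwice} yields
\begin{equation}
-2\log F(r)=\int_0^r(r-x)\,V(x)\,dx ,
\end{equation}
and \eqref{eq:bessel} follows by differentiating twice.

Two moments of $D$ can be read off at $r\to0$. By \eqref{eq:laplace} and monotone convergence, $r^2U(r)$ tends to
$\EE[D^2]/\Gamma(1-1/\alpha)$. Since $0\leq V\leq1$, we get
\begin{equation*}
\EE[D^2]=\alpha(\alpha-1)\,\Gamma(1-1/\alpha) .
\end{equation*}
Up to the choice of units, this is the result of \cite{CMR} mentioned in the introduction.

Similarly, the first expression in \eqref{eq:V} shows that $r^{2-2\alpha}V(r)$ tends to
$\EE[D^{2-2\alpha}]/((\alpha-1)\Gamma(1-1/\alpha))$. On the other hand, the Weber--Schafheitlin integral \cite[Section 13.41]{Watson}
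gives
\begin{equation*}
I\equiv\int_0^\infty x^{-\alpha}K(x,x)\,dx=\frac1{2\alpha}\int_0^\infty x^{-2\nu}J_\nu(x)^2\,dx
=\frac{\sqrt\pi\ \Gamma(2\alpha-1)}{\alpha\,2^{2\alpha}\,\Gamma(\alpha)^2\,\Gamma(2\alpha-\frac12)} .
\end{equation*}
The operator $T_r$ is positive and, by dominated convergence, its trace is equivalent to
$I\,r^{2\alpha}/(\alpha\mathrm B(\alpha,\frac12))$. The same is then true of $-\log F(r)$. Comparing the two estimates, we find
\begin{equation*}
\EE\big[D^{2-2\alpha}\big]=\frac{2\,(\alpha-1)\,\Gamma(1-1/\alpha)\,\Gamma(\alpha+\frac12)^2}{\sqrt\pi\,\alpha\,\Gamma(\alpha)^2\,\Gamma(2\alpha-\frac12)} .
\end{equation*}
As a check, the right-hand side tends to $1$ when $\alpha\to1$. At $\alpha=2$ it equals $3\sqrt\pi/10$, in agreement with the expansion
$3/\sinh^2(\sqrt{3/2}\,r)=2/r^2-1+3r^2/10+\cdots$ of the Brownian two-point function.

\section{Conclusion}
\label{sec:conclusion}
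Formula \eqref{eq:biratio} shows that the two-point function of bipartite maps is determined by $R$ and by the linear part of the
dividing line recursion, with no bound on the face degrees. For large faces, this linear part is the Wiener--Hopf factor of the
hypergeometric function \eqref{eq:psi}, and this is what makes the stable two-point function computable.

In \cite{G16}, the recursion also gives the law of hull perimeters, because it can be solved from any initial value. Here the
initial data form a whole sequence $(X_j)$, which keeps track of the faces crossing the dividing line. We have solved
\eqref{eq:onesided} only for the initial condition $X_j=0$, and the law of hulls in the stable spaces remains to be found. The same
holds for their three-point function and for the law of their radius.

Finally, our proof of \eqref{eq:bessel} is analytic. We do not know whether the Bessel point process and its Beta marks can be
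constructed directly from the stable carpet or gasket.

\appendix
\section{Derivation of \eqref{eq:chi}}
\label{app:paths}
Let $N_a(h)$ be the number of paths with $a$ steps $\pm1$ and total displacement $h$. Cutting a path at its marked down step gives
$n_p(h)=\sum_{a+a'=2p-2}N_a(h)N_{a'}(-h)$, which is even in $h$. For small $X>0$, we have the classical formula
\begin{equation*}
\sum_{a\geq 0}N_a(h)X^a=\frac{Y^{|h|}}{\sqrt{1-4X^2}}\ ,\qquad Y+\frac1Y=\frac1X\ ,\quad 0<Y<1 .
\end{equation*}
With $c=(2+y+y^{-1})/4$, we deduce
\begin{equation*}
\begin{split}
\sum_{p\geq1}X^{2p-2}\sum_hn_p(h)\,y^h&=\frac1{1-4X^2}\ \frac{1-Y^4}{1-Y^2(y+y^{-1})+Y^4}
=\frac1{(1-4cX^2)\sqrt{1-4X^2}}\\
&=\int_0^1\Big(1-4X^2\big(c+(1-c)v^2\big)\Big)^{-3/2}dv .
\end{split}
\end{equation*}
Since $(1-4x)^{-3/2}=\sum_{p\geq1}p\binom{2p-1}px^{p-1}$, extracting the coefficient of $X^{2p-2}$ gives
\begin{equation*}
\sum_hn_p(h)\,y^h=p\binom{2p-1}p\int_0^1\big(c+(1-c)v^2\big)^{p-1}dv .
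\end{equation*}
Multiply by $q_pR^{p-1}$ and sum over $p$. Since $G$ converges beyond $R$, the sum converges for real $y$ close to $1$, hence absolutely in
a neighborhood of the unit circle. This is \eqref{eq:chi}.

\section{The scaling limit of $\Phi_k$}
\label{app:edge}
The densities $\rho$ and $\rho^\star$ are even, so their Hankel matrices split into an even block of size $\lceil k/2\rceil$ and an odd
block of size $\lfloor k/2\rfloor$. In the variable $\zeta=1-x^2/4\in(0,1)$, the two blocks of $\rho^\star$ correspond to the Jacobi
weights $\zeta^\nu(1-\zeta)^{-1/2}$ and $\zeta^\nu(1-\zeta)^{1/2}$. By \eqref{eq:thin} and Heine's formula, $\Phi_k$ is a product of two
factors of the form
\begin{equation}
\EE\prod_{i=1}^N\big(1-\sigma(\zeta_i/\ve^2)\big) ,
\label{eq:jacobi}
\end{equation}
where $(\zeta_1,\ldots,\zeta_N)$ has a density proportional to $\prod_{i<j}(\zeta_i-\zeta_j)^2\prod_i\zeta_i^\nu(1-\zeta_i)^{\mp1/2}$. In
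both cases $2N\ve\to r$. We show that \eqref{eq:jacobi} tends to $F(r)$, using two known facts about these Jacobi ensembles:
\begin{itemize}
\item[(j1)] The points $4N^2\zeta_i$ form a determinantal process whose kernel converges to $K$, uniformly on bounded sets \cite{KV}.
\item[(j2)] The one-point density of the $\zeta_i$ is at most a constant times $N/\sqrt{\zeta(1-\zeta)}$. This follows by summation from
the uniform bound on orthonormal Jacobi polynomials with parameters at least $-1/2$ \cite{NEM}.
\end{itemize}
Fix $H>0$ and keep in \eqref{eq:jacobi} only the points with $4N^2\zeta_i\leq H$. The resulting expectation is a Fredholm determinant on
$[0,H]$. By (j1), the continuity of $\sigma$ and Hadamard's inequality, it converges to $\EE\prod_{x_i\leq H}(1-\sigma(x_i/r^2))$. This
quantity decreases to $F(r)$ as $H\to\infty$. By (j2), the error due to the discarded points is at most
\begin{equation*}
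\EE\sum_{i:\,4N^2\zeta_i>H}\Big(\frac{\ve^2}{\zeta_i}\Big)^\alpha
=O\Big(N\ve^{2\alpha}\int_{H/(4N^2)}^1\frac{\zeta^{-\alpha-1/2}}{\sqrt{1-\zeta}}\,d\zeta\Big)=O\big(H^{1/2-\alpha}\big),
\end{equation*}
uniformly in the scaling limit. Letting $H\to\infty$ completes the proof that $\Phi_k\to F(r)^2$.

\begin{thebibliography}{99}

\bibitem{ABM} J.~Ambj\o rn, T.~Budd and Y.~Makeenko, Generalized multicritical one-matrix models, \emph{Nuclear Phys. B} 913 (2016), 357--380.

\bibitem{AW} J.~Ambj\o rn and Y.~Watabiki, Scaling in quantum gravity, \emph{Nuclear Phys. B} 445 (1995), 129--142.

\bibitem{BE} E.~Basor and T.~Ehrhardt, Determinant computations for some classes of Toeplitz--Hankel matrices, \emph{Oper. Matrices} 3 (2009), 167--186.

\bibitem{BO} A.~Borodin and A.~Okounkov, A Fredholm determinant formula for Toeplitz determinants, \emph{Integral Equations Operator Theory} 37 (2000), 386--396.

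\bibitem{BBG} G.~Borot, J.~Bouttier and E.~Guitter, A recursive approach to the $O(n)$ model on random maps via nested loops, \emph{J. Phys. A} 45 (2012), 045002.

\bibitem{GEOD} J.~Bouttier, P.~Di Francesco and E.~Guitter, Geodesic distance in planar graphs, \emph{Nuclear Phys. B} 663 (2003), 535--567.

\bibitem{BDG} J.~Bouttier, P.~Di Francesco and E.~Guitter, Planar maps as labeled mobiles, \emph{Electron. J. Combin.} 11 (2004), R69.

\bibitem{BG12} J.~Bouttier and E.~Guitter, Planar maps and continued fractions, \emph{Comm. Math. Phys.} 309 (2012), 623--662.

\bibitem{BGblock} J.~Bouttier, E.~Guitter et al., Distance statistics of block-weighted planar quadrangulations, arXiv:2609.06234.

\bibitem{CMR} N.~Curien, G.~Miermont and A.~Riera, The scaling limit of planar maps with large faces, arXiv:2501.18566.

\bibitem{DG} B.~Duplantier and E.~Guitter, Liouville quantum duality and random planar maps II, arXiv:2604.24180.

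\bibitem{Feller} W.~Feller, \emph{An Introduction to Probability Theory and Its Applications}, Vol.~II, second edition, Wiley, 1971.

\bibitem{GC} J.~S.~Geronimo and K.~M.~Case, Scattering theory and polynomials orthogonal on the unit circle, \emph{J. Math. Phys.} 20 (1979), 299--310.

\bibitem{G15a} E.~Guitter, The distance-dependent two-point function of triangulations: a new derivation from old results, \emph{Ann. Inst. Henri Poincar\'e D} 4 (2017), 177--211.

\bibitem{G15b} E.~Guitter, The distance-dependent two-point function of quadrangulations: a new derivation by direct recursion, \emph{Ann. Inst. Henri Poincar\'e D} 4 (2017), 213--244.

\bibitem{G16} E.~Guitter, Eulerian triangulations: two-point function and hull perimeter statistics, arXiv:1606.06532.

\bibitem{Krikun} M.~Krikun, Local structure of random quadrangulations, arXiv:math/0512304.

\bibitem{KV} A.~B.~J.~Kuijlaars and M.~Vanlessen, Universality for eigenvalue correlations from the modified Jacobi unitary ensemble, \emph{Int. Math. Res. Not.} 2002, no.~30, 1575--1600.

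\bibitem{Kwasnicki} M.~Kwa\'snicki, Spectral analysis of subordinate Brownian motions on the half-line, \emph{Studia Math.} 206 (2011), 211--271.

\bibitem{LGM} J.-F.~Le Gall and G.~Miermont, Scaling limits of random planar maps with large faces, \emph{Ann. Probab.} 39 (2011), 1--69.

\bibitem{Marzouk} C.~Marzouk, On scaling limits of planar maps with stable face-degrees, \emph{ALEA Lat. Am. J. Probab. Math. Stat.} 15 (2018), 1089--1122.

\bibitem{NEM} P.~Nevai, T.~Erd\'elyi and A.~P.~Magnus, Generalized Jacobi weights, Christoffel functions, and Jacobi polynomials, \emph{SIAM J. Math. Anal.} 25 (1994), 602--614.

\bibitem{Watson} G.~N.~Watson, \emph{A Treatise on the Theory of Bessel Functions}, second edition, Cambridge University Press, 1944.

\end{thebibliography}

\end{document}
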